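# Graphs with no $\mathcal K_8^{-3}$ minor, and graphs with no $K_7$ minor, are 7-colorable

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $\mathcal K_t^{-s}$ be the family of graphs obtained from $K_t$ by deleting $s$ edges. A *$\mathcal K_t^{-s}$ minor* is a minor in this family.

**Previous results.** Lafferty and Song [LS] proved that graphs with no $\mathcal K_8^{-4}$ minor are 7-colorable. I know of no later improvement.

On seven vertices, following [NT, DNR], Erginsoy [Er] and Kawarabayashi and Simon [KS] proved that graphs with no $K_7^-$ minor are 6-colorable. For graphs with no $K_7$ minor, the best bound is 8 colors, due to Albar and Gonçalves [AG]. Whether 7 colors suffice is recorded as open in [LS, RST, NT, Dv].

**New results.**

**Theorem 1.** *Every graph with no $\mathcal K_8^{-3}$ minor is 7-colorable.*

**Theorem 2.** *Every graph with no $K_7$ minor is 7-colorable.*

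Theorem 1 strengthens the main theorem of [LS]. It follows from an extremal result.

**Theorem 3.** *Every 5-connected graph with $n$ vertices and at least $4n-6$ edges has a $\mathcal K_8^{-3}$ minor.*

The bound cannot be lowered to $4n-7$, as $K_7$ and the join of $C_4$ with $C_5$ show.

Lafferty and Song also raise the 7-colorability of graphs with no $\mathcal K_8^{-2}$ minor. That statement would imply both Theorems 1 and 2, and I do not prove it.

Section 3 proves Theorem 3. Sections 4–6 prove Theorem 2 and are independent of Section 3.

## 2. Notation and quoted results

Graphs are finite and simple, and $+$ between graphs denotes disjoint union. Call $G$ *critical* if it is not 7-colorable but all its proper minors are.

A critical graph is 7-connected [M1], and it satisfies $\alpha(G[N(v)])\le d(v)-6$ for every $v$ [Di]. So it is $K_8$ or has minimum degree at least 8. Hence Theorem 3 implies Theorem 1.

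For $Y\subseteq V=V(G)$, let $N(Y)$ be the set of its neighbors outside $Y$. Put $\overline Y=V\setminus(Y\cup N(Y))$ and
$$\rho(Y)=|\{\text{edges with an end in }Y\}|-4|Y|.$$
Call $Y$ *dense* if $|N(Y)|\le4$ and $\rho(Y)>0$, and *light* if it has no dense subset. Two sets are *apart* if they are disjoint and nonadjacent. The graph $G$ is *bilight* if no two dense sets are apart.

Let $T\supseteq N(Y)$ be disjoint from $Y$, and let $F$ be a graph with $T\subseteq V(F)$. We say that $Y$ *realizes* $F$ on $T$ if $G[Y\cup T]$ has a model of $F$ in which each $t\in T$ lies in its own branch set. The default is $T=N(Y)$.

Vertices of $F-T$ are *extra*. An extra vertex is *full* if it is adjacent to all of $T$. For $|T|\in\{4,5\}$, a *dart* has a single extra vertex, which is full, and a vertex of $T$ (the *center*) adjacent to at least $|T|-2$ other vertices of $T$. Let $f=f(T)$ be the number of nonadjacent pairs in $G[T]$.

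The following results come from 2026 preprints. In (A)–(C), $Y$ is light and $|T|=5$.

* **(A)** [Dv, Theorem 4; DNR, Lemma 5.6] If $\rho(Y)\ge\min\{f,(f+3)/2\}$, then $Y$ realizes $K_5$.
* **(B)** [CDTY, Theorem 3.3; Er, Theorem 4.1] If $\rho(Y)\ge2$, then $Y$ realizes two extra vertices with at least 10 of their 11 possible incident edges.
* **(C)** [DNR, Theorem 2.9] Suppose $\rho(Y)=1$ and no vertex of $Y$ is adjacent to all of $T$. Then $Y$ realizes two extra vertices that either are both full, or are adjacent and miss at most one vertex of $T$ each, not the same one.
* **(D)** [DNR, Theorem 2.7; CDTY, Lemma 3.1] An inclusion-minimal dense set $W$ realizes a clique if $|N(W)|\le3$, and two adjacent full extra vertices if $|N(W)|=4$.
* **(E)** [DNR, Lemma 3.3] Call $U\ne\emptyset$ *reducible* if $|N(U)|\le4$, $\rho(U)\le0$, $|V\setminus U|\ge3$, and either $U$ realizes a clique, or $|U|\ge2$ and $U$ realizes a dart. Replacing a maximal reducible set by its clique or dart preserves bilightness. If $|X|=5$ and $V\setminus X$ is light, replacing a maximal reducible subset of $V\setminus X$ preserves this lightness. Neither operation decreases $|E|-4|V|$.

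## 3. Proof of Theorem 3

We work in the framework of [DNR], extending its dart reductions to cuts of size five. Put $\phi(G)=|E|-4|V|$. For $T=N(Y)$,
$$\rho(Y)+\rho(\overline Y)=\phi(G)+4|T|-|E(G[T])|.\tag{1}$$
When $|T|=5$, the right side is $\phi(G)+10+f$.

In (B) and (C), contracting a suitable extra vertex into $T$ gives a dart. In (B) we have five options. For a suitable labeling $T=\{t_1,\dots,t_5\}$, the dart can contain all edges at $t_5$, or, for any $i\le4$, all edges from $t_i$ within $\{t_1,\dots,t_4\}$. Consequently:

**(B′)** Under (B), a dart can supply any prescribed missing edge of $T$. If $f\ge4$, some dart supplies two missing edges.

Since 5-connected graphs are bilight, Theorem 3 follows from part (ii) below.

**Proposition 4.** *Let $G$ have no $\mathcal K_8^{-3}$ minor.*

*(i) If $X$ is a 5-clique, $V\setminus X$ is light and $\phi(G)\ge-7$, then $V\setminus X$ realizes two adjacent full extra vertices on $X$.*

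*(ii) If $G$ is bilight and $|V|\ge2$, then $\phi(G)\le-7$.*

*Proof.* We run the same argument twice, first for (i) and then for (ii). In (ii), put $X=\emptyset$. In (i), note that $\rho(V\setminus X)=\phi(G)+10\ge3$. Take a counterexample with fewest vertices, and then fewest edges. Counting edges gives $|V|\ge9$.

A *piece* is a set $B\subseteq V\setminus X$ with $|B|\ge2$ and $|N(B)|=5$ that realizes a dart. By (B), every light subset of $V\setminus X$ with at most five neighbors and $\rho\ge2$ is a piece.

**Step 1.** *No subset of $V\setminus X$ is reducible. Moreover, if $U\subseteq V\setminus X$ is light, $|N(U)|\le4$ and $|V\setminus U|\ge3$, then $U$ contains no piece, and $U\cup N(U)$ contains no 5-clique.*

The first assertion follows from (E).

A dart on a 5-set contracts to a dart on any 4-subset, and to a clique on any smaller subset. Given a piece $B\subseteq U$, take a minimum $N(U)$–$N(B)$ separator in $G[U\cup N(U)]-B$. By Menger's theorem it is linked to a subset of $N(B)$. So the side containing $B$ realizes a dart or a clique, and is reducible. The argument for a 5-clique is the same.

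Step 1 has the following consequences.

* In (i), every piece $B$ has five disjoint $X$–$N(B)$ paths in $G-B$.
* In (ii), $\overline B$ is light for every piece $B$, and $V\setminus T$ is light for every 5-clique $T$. For an offending dense set $Y$, apply Step 1 to $U=\overline Y$.
* In (ii), if two pieces are apart, their neighborhoods are joined by five disjoint paths avoiding both pieces.

**Step 2 (for (ii)).** *Suppose $Y$ and $\overline Y\ne\emptyset$ are light, $|N(Y)|=5$ and $\rho(Y)\ge4$. Then neither $\overline Y$ (on $N(Y)$) nor any piece apart from $Y$ realizes $K_5$. Also $\rho(Y)\ge5$, $Y$ realizes $K_5$, and $\rho(\overline Y)\le3$.*

Suppose $\overline Y$ realizes $K_5$. Deleting $\overline Y$ and completing $N(Y)$ gives a smaller minor with $\phi=\rho(Y)-10\ge-6$. It is bilight, since of two sets that are apart, one avoids the clique. This contradicts minimality. The five paths above extend this conclusion to pieces.

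By (A) and (1), we now have $\rho(Y)\ge5$ and $\rho(Y)>(f+5)/2$. So $Y$ realizes $K_5$. Exchanging the two sides shows that $\rho(\overline Y)\le3$.

Call a piece $B$ *small* if it is light, $\overline B\neq\emptyset$ and $\rho(B)\le3$.

**Step 3.** *In (i), every piece with $\overline B\ne\emptyset$ has $\rho(B)\le2$. In both cases, a small piece realizes a dart supplying at least $\rho(B)-1$ missing edges of $T=N(B)$.*

In (i), contracting the five paths makes $T$ a clique. If $\rho(B)\ge3$, minimality gives the required extra vertices on $T$, and the paths extend the model to $X$. This proves the first assertion.

By (B′), only two cases of the second assertion remain.

*Case $\rho(B)=2$, $f=0$.* The other side realizes a full vertex. In (i) with $T\ne X$, use a vertex of $X\setminus T$ and the five paths. Otherwise $\overline B$ is light with $\rho(\overline B)>0$, so one of its components has five neighbors. Together with (B), this gives a $\mathcal K_8^{-3}$ minor.

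*Case $\rho(B)=3$, $f\le3$.* We are in (ii), and $\rho(\overline B)\ge f+1$. Both sides realize $K_5$ by (A). Step 2 gives $\rho(\overline B)\le3$, so $f\le2$. Apply (i) to the minor on $B\cup T$ with $T$ completed: $B$ realizes two adjacent full vertices. The other side realizes a full vertex, together with a missing edge if $f\ge1$, by (B′). Again we get a $\mathcal K_8^{-3}$ minor.

**Step 4.** *There is no small piece.*

Let $B$ be a maximal one, and let $T=N(B)$. Replace $B$ by the dart of Step 3, with extra vertex $z$. The resulting minor $G'$ has $\phi(G')\ge\phi(G)$. By minimality, $G'$ has a minimal dense set $W$ avoiding $X$ in (i), or two minimal dense sets $W_1,W_2$ that are apart in (ii). In (ii), $W$ denotes either one.

The set $W$ meets $T\cup\{z\}$. Otherwise it is dense in $G$, contrary to the lightness of $V\setminus X$ in (i) or of $\overline B$ in (ii). Also, each vertex of $N_{G'}(W)$ has at least two neighbors in $W$, since removing a unique neighbor from $W$ would leave a dense set.

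We claim that $z\notin W$ and that at least two vertices of $T$ lie outside $W\cup N_{G'}(W)$. In (i), if this fails then $(W\setminus\{z\})\cup B$ has at most four neighbors, contrary to Step 1. In (ii), apply the preceding paragraph to the other $W_i$.

So $z\in N_{G'}(W)$ and $|W\cap T|\ge2$. The center $u$ of the dart has three neighbors in $T$. This forces
$$T=\{u,s_1,s_2,s_3,s_4\},\qquad W\cap T=\{s_1,s_2\},\qquad N_{G'}(W)=Q\cup\{z\},$$
where $|Q|\le3$ and $Q\cap T=\{u\}$.

Put $U=W\cup B$ and $Y=W\setminus T$. Then $Y$ is light, $N(U)=Q\cup\{s_3,s_4\}$, and
$$\rho(U)=\rho(B)+\rho(Y)+m-8.\tag{2}$$
Here $m\le1+2|Q|$ counts the edges of $G[Q\cup\{s_1,s_2\}]$ incident with $s_1$ or $s_2$.

Suppose $|Q|\le2$. In (i) this contradicts Step 1. In (ii), (2) gives $\rho(U)\le0$, and then (1) makes $\overline U\subseteq\overline B$ dense, which is impossible. So $|Q|=3$.

Apply (D) to $W$ in $G'$, and contract one extra vertex into $z$ and the other into $u$. Since $u$ is adjacent in $G'$ to $s_3$ or $s_4$, we obtain a dart on $N(U)$. Thus $U$ is a piece. By maximality of $B$, it is not small.

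In (i), it follows that $U=V\setminus X$, so $Q$ is a triangle and $\rho(U)\ge3$. By (2) and Step 3, $\rho(Y)=2$ and $m=7$. Then $Y$ is a small piece whose neighborhood is a clique, contrary to Step 3.

In (ii), we first show that $\rho(U)\ge4$. Otherwise (1) gives $\rho(\overline U)\ge1+f(N(U))$. Then $N(U)$ is a clique or $\overline U$ is a piece. Either way $U$ is light, and hence small.

By (2), $\rho(Y)\ge2$, so $Y$ is a piece. Write $U_i,Y_i$ for the sets arising from $W_i$. Each $U_i$ is apart from the piece $Y_{3-i}$, so it is light. Step 2 gives $\rho(U_1)\ge5$, and then (2) gives
$$\rho(Y_1)\ge10-m\ge f(N(Y_1)).$$
So $Y_1$ realizes $K_5$, contradicting Step 2 for $U_2$.

**Step 5.** *Every edge $uv$ not inside $X$ lies in at least four triangles.*

Otherwise $\phi(G/uv)\ge\phi(G)$. So $G/uv$ has a minimal dense set $W_1$ avoiding $X$ in (i), or two such sets $W_1,W_2$ that are apart in (ii). Neither contains the contracted vertex, since its preimage would have $\rho\le0$ and be reducible by (D).

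We may assume that $W_1$ is light in $G$. It then has five neighbors, including $u$ and $v$. Moreover, $\rho(W_1)$ exceeds the number of common neighbors of $u,v$ in $W_1$. By (B) or (C), $W_1$ is a piece.

In (i) it is small, as $N(W_1)\ne X$. In (ii), $W_2\subseteq\overline{W_1}$ is light, so it is also a piece. Both have $\rho\ge4$ by Step 4, contradicting Step 2.

**Step 6.** *$G$ is 6-connected.*

Suppose a minimum cut $T$ has size $k\le5$. One side $Y$ avoids $X$ and has $\rho(Y)\le0$ if $k\le4$, or $\rho(Y)\le3$ if $k=5$. In the latter case both sides are light, and we use Steps 2 and 3.

The degrees in $Y$ are at least 5 and sum to at most $8|Y|+6$. Hence some $v\in Y$ has degree at most 9. Take a $k$-fan from $v$ to $T$ in which each path contains just one neighbor of $v$. Extend these neighbors to a 5-set $Z\subseteq N(v)$.

We use the argument of [Er, Lemma 3.1]. By Step 5, each component $D$ of $G[N(v)\setminus Z]$ misses at most $|D|$ vertices of $Z$. So some $z\in Z$ is adjacent to every such component. Contract them all into $z$. Then $z$ is adjacent to the rest of $Z$, since a vertex of $Z$ with no neighbor in these components has four neighbors in $Z$. If $z$ is not on the fan and $k>0$, contract it into a vertex of $Z$ that is.

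With $v$ as a full vertex, we see that $Y$ realizes a clique if $k\le3$, and a dart if $k\ge4$. By Steps 1 and 4, $k=5$ and $Y=\{v\}$. Then $T$ is a clique and $\rho(\overline Y)\ge2$, so (B) gives a $\mathcal K_8^{-3}$ minor.

**Step 7: the final contradiction.** Deleting an edge not inside $X$ leaves a 5-connected graph. By minimality, $\phi(G)=-7$ in (i) and $\phi(G)=-6$ in (ii).

Suppose $|V|=9$. The complement of $G$ has maximum degree at most 2, with seven edges in (i) and six in (ii). It is not $C_5+2K_2$, since $X$ is a 5-clique in (i). So it has two vertices at distance at least 3 whose degrees sum to at least 4 in (i), or at least 3 in (ii). Contracting them in $G$ leaves at most three nonedges. Thus $|V|\ge10$.

No vertex $v$ of degree 6 lies in a 5-clique. Otherwise, taking the clique to be $X$ if $v\in X$, Step 5 gives 19 edges in $N[v]$, and a component of $G-N[v]$ supplies six more.

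Hence $\sum_{v\notin X}(8-d(v))\ge9$, so at least five vertices outside $X$ have degree at most 7. If they were pairwise adjacent, all would have degree 7 and there would be at least nine of them, which is impossible. Choose two nonadjacent ones, $v$ and $v'$.

Take six internally disjoint induced $v$–$v'$ paths. Let $F$ be the graph whose vertices are their six interiors, two being joined when they are nonadjacent in $G$. It suffices to reduce $F$ to two edges.

If $d(v)=7$, call its unused neighbor a *spare*, and likewise for $v'$. By Step 5, $\Delta(F)\le2$, and a spare misses at most two interiors, each of $F$-degree at most 1. Adding a spare to an interior $P$ that it sees removes each edge $PP'$ of $F$ for which it also sees $P'$.

*Degrees 6 and 7.* Here $F$ is a matching. If it has three edges, the spare removes one.

*Degrees 7 and 7.* We first arrange two disjoint spares. If the spares coincide, use the path through the spare in place of a path with at least two interior vertices. If there is no such path, then $N(v)=N(v')$. In that case take a component $C$ of $G-N[v]-v'$, route the paths through six of its neighbors, and use $C$ as a second spare.

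If $|E(F)|\le4$, each spare sees both ends of at least $|E(F)|-2$ edges, which suffices. Otherwise $F$ is $C_6$, $2C_3$, $C_5+K_1$, $C_4+K_2$, $C_3+P_3$ or $P_6$. In each case two vertices cover at least $|E(F)|-2$ edges whose ends both have degree 2. Add the spares to these two.

*Degrees 6 and 6.* We may assume that $F$ is a perfect matching. Label $N(v)$ by its three pairs $u_i,w_i$, and use primes for the corresponding vertices of $N(v')$.

Suppose two interiors have more than one vertex. Contract these two to edges and the others to vertices. Up to symmetry there are two cases, with these branch sets:

* If they start at $u_1,u_2$, use $v,\ u_1,\ u_2,\ w_1,\ w_2,\ u_3,\ \{w_3,v'\},\ \{u_1',u_2'\}$.
* If they start at $u_1,w_1$, use $v,\ u_1,\ u_1',\ w_1,\ w_2,\ w_3,\ \{u_2,v'\},\ \{u_3,w_1'\}$.

Otherwise we may assume that all interiors are single vertices, except possibly the one at $u_1$. A component $C$ of $G-N[v]-N[v']$ has at least six neighbors.

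* If $C$ sees all of $N(v)$, use $v$, $C$, $\{u_2,v'\}$ and the other five neighbors of $v$. The case of $N(v')$ is symmetric. In the remaining cases $C$ sees $u_1$ and $u_1'$.
* If $C$ also sees $w_1$, use $v$, $v'$, $C\cup\{u_1,u_1'\}$ and the five common neighbors.
* If not, use $v,\ u_1,\ C,\ w_1,\ w_2,\ w_3,\ \{u_2,v'\},\ \{u_3,u_1'\}$.

Each list has at most three nonadjacent pairs, a contradiction. ∎

## 4. Minors from Kempe chains

An *$H$-scheme* is a properly colored graph with the following properties. It contains the vertices of $H$, called *roots*, and these have distinct colors. For each $xy\in E(H)$, it contains a two-colored $x$–$y$ path $P_{xy}$. We may always discard everything except the roots and these paths.

Call $H$ *contractible* if every $H$-scheme has a model of $H$ with each root in its own branch set (see [KPR]). We use a theorem of Kriesell and Mohr [KM].

**(F)** Every graph with at most five vertices and at most six edges is contractible.

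I recall the idea of proving the next lemma by matroid union from a source I cannot identify, and I claim no credit for it.

**Lemma 5.** *Bipartite graphs are contractible.*

*Proof.* We use induction on the order of the scheme. Let $P,Q$ be the sides of $H$. Let $V_p$ be the color class of $p\in P$, and let $Y$ be the set of nonroots that have the color of a vertex of $Q$. By symmetry, assume $|Y|\ge\sum_p(|V_p|-1)$. If $Y=\emptyset$, all the paths are edges and we are done.

For each $p\in P$, form a multigraph on $V_p$. For each $y\in Y$ lying on a path $P_{pq}$, join its two neighbors on that path by an edge labeled $y$. Let $r_p$ be the rank function of the resulting graphic matroid on $Y$, with unused labels treated as loops.

We have $\sum_pr_p(Y)\le|Y|$. Choose a minimal nonempty $Z\subseteq Y$ with $\sum_pr_p(Z)\le|Z|$. Then
$$\min_{Z'\subseteq Z}\Big(|Z\setminus Z'|+\sum_pr_p(Z')\Big)=\sum_pr_p(Z).$$
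By the matroid union theorem, the matroids restricted to $Z$ have pairwise disjoint bases $Z_p$.

Contract each component of the forest $(V_p,Z_p)$, together with the vertices labeling its edges, to one vertex with the color of $p$. Delete the rest of $Z$. If $y\in Z$ lies on $P_{pq}$, its two neighbors on that path have now been identified. So omitting all such $y$ turns $P_{pq}$ into a two-colored walk. The roots remain distinct. We have found a smaller scheme as a minor, and induction applies. ∎

Call a six-vertex graph *good* if at least one of the following holds:

* (a) its vertex set is the union of two cliques;
* (b) it has a vertex of degree at least 4 whose deletion leaves at least four edges;
* (c) it has at least nine edges.

**Lemma 6.** *The complement $H$ of a good graph is contractible.*

*Proof.* Case (a) is Lemma 5. In case (b), $H$ has a vertex $h$ of degree at most 1, and (F) applies to $H-h$. If $h$ has a neighbor $h'$, first contract $P_{hh'}-h$ into $h'$. In case (c), either the same argument applies or $H$ is $C_6$ or $2K_3$. Use Lemma 5 for $C_6$, and (F) twice for $2K_3$. ∎

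## 5. Graphs on nine vertices

To *fold* a graph, choose an independent set, and delete each of its vertices or contract it into a neighbor. We write $x\to y$ for contracting $x$ into $y$.

**Lemma 7.** *Let $W$ be a $K_4$-free graph on six vertices with $\alpha(W)\le2$. Then either $W$ folds to $K_4$ by contracting two disjoint edges, or $W$ is partitioned into two triangles, each containing a vertex of degree 2.*

*Proof.* Suppose adjacent vertices $p,p'$ are both adjacent to both ends of a path $qrst$ on the other four vertices. Then $qt$ is a nonedge, and $q\to r$, $t\to s$ gives $K_4$.

If the complement of $W$ is not bipartite, then $W$ has an induced $C_5$. The sixth vertex has three consecutive neighbors on it, which gives this configuration.

Otherwise $W$ splits into two triangles. Suppose each vertex of one triangle has a neighbor in the other. If two of them share such a neighbor, the configuration appears again. If not, $W$ is a prism with matching edges $a_ib_i$, and $a_1\to b_1$, $b_2\to a_2$ gives $K_4$. ∎

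**Lemma 8.** *Let $L$ be a $K_4$-free graph on nine vertices with $\alpha(L)\le3$ and $\Delta(L)\le4$. Suppose $L$ does not fold to a good graph. Then $L$ is partitioned into three triangles, and one of the following holds.*

* *(I) Each triangle contains a vertex of degree 2.*
* *(II) The triangles are $aa'a''$, $spt$, $qq'q''$, and the other edges are $as$, $tq$, and one or both of $pa,pq$.*

*Proof.* Let $y$ be a vertex of minimum degree. Its nonneighbors induce a graph with $\alpha\le2$.

**Degree at most 1.** Let $W$ be induced by seven nonneighbors of $y$. Then $\delta(W)\ge3$. The complement of $W$ is triangle-free and not bipartite, so it contains $C_5$ or equals $C_7$. Choose $b\in V(W)$ off the $C_5$ in the first case, and arbitrarily in the second.

The second outcome of Lemma 7 is impossible for $W-b$. So $W-b$ folds to $K_4$, and $b$ sees at least two of the four resulting vertices. Deleting $y$ as well gives (b).

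**Degree 4.** Since the Ramsey number $R(4,3)$ is 9, $L$ has an independent triple. The other six vertices span six edges. The neighborhood of each vertex of the triple contains at least two nonedges. We can choose three distinct nonedges, one from each neighborhood, unless all three neighborhoods induce the same $C_4$. That would force degree 5. Folding to supply the three nonedges gives (c).

**Degree 3.** Let $N=N(y)=\{a,b,c\}$ and $W=L-N[y]$.

Suppose first that $W$ folds to a triangle by two contractions. If $N$ contains an edge, folding $y$ makes $N$ a triangle, giving (a). Otherwise folding $y$ supplies two edges in $N$. In this case $N$ dominates $W$, and each of its vertices has at least two neighbors in $W$. One branch set of the triangle is a singleton, so some vertex of $N$ sees two branch sets. We get at least $3+2+4$ edges, giving (c).

Such a fold exists if $W=C_5$. Otherwise $W$ splits into a triangle $T$ and an edge $qq'$. If some $p\in T$ sees $q'$ but not $q$, use $p\to q'$ and $q\to q'$. So we may assume that $T=\{w,p,p'\}$, that $p,p'$ miss $q,q'$, and that $w$ sees both or neither of $q,q'$.

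If $p$ sees $a$, and $\{q,q'\}$ sees both $b$ and $c$, then $p\to a$, $q\to q'$, $y\to b$ gives (a). Exclude this and the symmetric situations.

*Suppose $w$ sees neither.* Each of $q,q'$ has at least two neighbors in $N$, and each vertex of $T$ has at least one. By the exclusion, we may assume that $q,q'$ both see $a,b$, and that $c$ has no neighbor in $W$. So $c$ sees $a$ and $b$. As $\Delta(L)\le4$, no edge joins $T$ to $N$, a contradiction.

*Suppose $w$ sees both.* Then $w$ misses $N$, and the pairs $\{p,p'\}$ and $\{q,q'\}$ play symmetric roles. By the exclusion, some vertex of $N$, say $c$, has no neighbor in $W$. So $c$ sees $a$ and $b$. By the degree bounds, each of $p,p',q,q'$ sees exactly one of $a,b$, two on each. We may assume that $pa$ and $qb$ are edges. Then $y\to a$, $p\to a$, $q\to b$ adds $ab,aw,bw$ to six existing edges, giving (c).

**Degree 2.** Let $N(y)=\{a,b\}$. Unless stated otherwise, each fold includes $y\to a$, which supplies $ab$. By Lemma 7 and (a), the other six vertices form triangles $T_1,T_2$, and some $s_i\in T_i$ has no neighbor in $T_{3-i}$.

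If both triangles contain a vertex of degree 2 in $L$, then $\alpha(L)\le3$ forces $ab\in E(L)$, and (I) holds. So assume that every vertex of $T_1=\{s,p,t\}$ has a neighbor outside $T_1$, where $s=s_1$ sees $a$.

The following folds give (a), so $b$ misses $T_2$ and $t$.

* If $b$ sees $q\in T_2$, use $s\to a$, $q\to b$.
* If $b$ sees $t$ and $p$ sees $a$, use $t\to b$ and delete $s_2$.
* If $b$ sees $t$ and $p$, use $s\to a$ and delete $s_2$.
* If $b$ sees $t$ and $p$ sees $q\in T_2$, use $s\to a$, $q\to p$.

By symmetry $b$ misses $p$. As $L$ is $K_4$-free, we may assume that $t$ misses $a$, so $t$ sees some $q\in T_2$. If $b$ sees $s$, then $s\to p$, $q\to t$ gives (a). Hence $N(b)=\{y,a\}$.

If $a$ or $p$ has a neighbor in $T_2-q$, then $s\to a$, $q\to t$ gives (b) at the vertex $t$. If $t$ has a second neighbor in $T_2$, keep $y$, delete $s_2$, and use $a\to s$, $t\to p$ to get (a).

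Finally, $p$ sees $a$ or $q$, so $\Delta(L)\le4$ rules out the edge $aq$. Thus (II) holds. ∎

**Corollary 9.** *Such a graph $L$ has at least three vertices of degree 2. If $d_L(x)\ge3$, then:*

1. *some independent triple contains two neighbors of $x$;*
2. *for either other vertex $w$ of the triangle of $x$, some independent triple meets $N_L[x]$ exactly in $w$.*

*Proof.* The first assertion is clear. In (I), extend a neighbor of $x$ outside its triangle (for 1), or the vertex $w$ (for 2), by degree-2 vertices from the remaining two triangles.

In (II), use $\{a',s,q\}$ or $\{a,t,q'\}$ for 1. For 2, use $\{w,t,q'\}$ if $x=a$, use $\{w,s,a'\}$ if $x=q$, and use $\{w,a',q'\}$ otherwise. ∎

## 6. Proof of Theorem 2

Let $G$ be a critical graph with $n$ vertices and no $K_7$ minor. Put $\psi=|E|-5|V|$. We use three known facts.

* Every graph with at least six vertices and no $K_7$ minor has $\psi\le-15$ [M2].
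* $G$ has at most one vertex of degree 8 [RST]. Consequently $n\ge29$.
* A 7-connected graph on at least 19 vertices has a $K_7$ minor if it has three 5-cliques whose union has at least 12 vertices [KT, Lemma 5].

We shall construct a minor that violates the first fact. Contracting a matching for this purpose is an idea of Robertson, Seymour and Thomas [RoST]. The use of Kempe chains follows [RS, NT].

**Claim 1.** *No edge lies in five triangles, and at most 12 vertices lie in 5-cliques.*

*Proof.* For an edge $uv$, put $D=d(u)+d(v)$. Then
$$9(n-2)-1+D\le2|E|\le10n-30.$$
So $D\le n-11$, and the 5-connected graph $G-u-v$ has $|E|-D+1\ge4n-3$ edges. By (A), it has a $K_5$ minor rooted at any five vertices. Five common neighbors of $u,v$ would therefore give a $K_7$ minor.

It follows that two distinct 5-cliques share at most one vertex or exactly four. It also follows that at most one vertex outside a 5-clique has four or more neighbors in it. By the third fact, a maximal family of 5-cliques pairwise sharing at most one vertex has at most two members. So at most $2\cdot6$ vertices lie in 5-cliques. ∎

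Let $A$ be the set of vertices of degree 9 that lie in no 5-clique. Put $\Gamma=G[A]$ and $L(v)=G[N(v)]$.

We repeatedly use the following observation. Suppose the sets $\{v_i\}\cup I_i$ are pairwise disjoint, where each $I_i\subseteq N(v_i)$ is nonempty and independent. Contracting these sets and 7-coloring the result gives a 7-coloring of $G-\{v_1,v_2,\dots\}$ in which each $I_i$ is monochromatic.

**Claim 2.** *For $v\in A$, the graph $L(v)$ satisfies the conclusions of Lemma 8 and Corollary 9.*

*Proof.* The graph $L(v)$ is $K_4$-free, with $\alpha\le3$ and $\Delta\le4$. Suppose that folding a triple $I$ gives a good graph. Color $G-v$ with $I$ monochromatic.

The coloring does not extend to $v$, so the other six neighbors receive the other six colors. Any two of them are joined by a two-colored path, since otherwise a Kempe change frees a color for $v$. These paths avoid $I$. By Lemma 6 they supply all the adjacencies missing after the fold. Together with $v$, we get a $K_7$ minor. ∎

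Fix a partition of each $L(v)$ into three triangles as in Lemma 8.

**Claim 3.** *The ends of an edge $vx$ of $\Gamma$ have exactly two common neighbors, namely the other vertices of the triangle of $x$ in $L(v)$.*

*Proof.* Suppose they have at least three. By Corollary 9(1), some independent triple $I_v\subseteq N(v)$ contains two neighbors of $x$. The triangle of $v$ in $L(x)$ has a vertex $w\ne v$ outside $I_v$. By Corollary 9(2), some independent triple $I_x\subseteq N(x)$ meets $N[v]$ only in $w$.

Color $G-v-x$ with both triples monochromatic. Then $v$ sees at most six colors, so we can color it. After that, $x$ sees at most $9-2-1=6$ colors. Thus $G$ is 7-colorable, a contradiction. ∎

So the neighbors of a vertex in $\Gamma$ form at most three pairwise nonadjacent cliques, which we call its *classes*. An edge of $\Gamma$ is *thick* if it lies in a triangle of $\Gamma$, and *thin* otherwise. Thus $xy$ is thin exactly when $\{y\}$ is a class of $x$.

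**Claim 4.** *$\Gamma$ has no induced 4-cycle whose edges are all thick.*

*Proof.* Let $v_1v_2v_3v_4$ be one, with indices modulo 4. Let $p_i\in A$ and $p_i'$ be the common neighbors of $v_i$ and $v_{i+1}$. Let $T_i$ be the triangle of $L(v_i)$ containing neither $v_{i-1}$ nor $v_{i+1}$.

By Claim 3, the eight vertices $p_i,p_i'$ are distinct and lie in no $T_j$. Also $T_i\cap T_{i+1}=\emptyset$. Since $L(v_i)$ is $K_4$-free, some $r_i\in T_i$ misses $p_{i-1}'$. By Claim 3, $I_i=\{p_i,p_{i-1}',r_i\}$ is independent.

Suppose we can choose $r_1\ne r_3$ and $r_2\ne r_4$. Color $G-\{v_1,\dots,v_4\}$ with each $I_i$ monochromatic. Each $v_i$ then has two available colors. Since $C_4$ is 2-choosable, the coloring extends to $G$, a contradiction.

So we may assume that $r=r_1=r_3$ is the only choice for $r_1$. Then $p_4'$ sees both other vertices $s,s'$ of $T_1$. The set $I=\{v_2,v_4,r\}$ is independent and lies in $N(v_1)\cap N(v_3)$. The set $J=\{p_2,p_3\}\subseteq N(v_3)$ is also independent.

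Color $G-v_1-v_3$ with $I$ and $J$ each monochromatic. Then $v_3$ sees at most six colors, so the coloring extends to $G-v_1$. As in Claim 2, the vertices of $R=N(v_1)\setminus I$ receive the six colors not used on $I$. In every extension, they are pairwise joined by two-colored paths.

Suppose some pair in $R$ has no such path avoiding $v_3$. In every extension, $v_3$ then has one of the pair's colors and has two neighbors of the other. So $v_3$ has exactly one available color, and the only repeated colors on $N(v_3)$ are those of $I$ and $J$. The pair's colors are therefore the available color and the color of $J$. Hence there is at most one such pair.

This pair is nonadjacent, so it is not inside the triangle $p_4'ss'$. Thus we can drop one of $p_1,p_1',p_4$ from $R$ so that no such pair remains. The other five vertices span at least four edges. By (F), they root a $K_5$ minor avoiding $I\cup\{v_1,v_3\}$. The branch sets $\{v_1\}$ and $I\cup\{v_3\}$ complete a $K_7$ minor. ∎

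Let $M$ be a matching of $\Gamma$. An *$M$-square* is an induced 4-cycle containing two edges of $M$; its other two edges are its *sides*. Let $c_M(e)$ be the number of $M$-squares through $e\in M$. Let $A_0$ be the set of isolated vertices of $\Gamma$.

**Claim 5.** *Contracting a suitable matching of $\Gamma$ increases $\psi$ by at least $|A\setminus A_0|/2$.*

*Proof.* Contracting $M$ loses its own edges, at most one edge for each triangle on an edge of $M$, and one edge for each $M$-square. By Claim 3, $\psi$ increases by at least
$$\sum_{e\in M}\big(2-c_M(e)/2\big).\tag{3}$$

Choose $M$ by these priorities, in order.

1. $M$ is a maximum matching.
2. The number of thick edges in $M$, plus the number of uncovered vertices incident with a thick edge, is maximum.
3. The number of $M$-squares is minimum.

For any matching satisfying the first two priorities, every square has a thin side. Otherwise, by Claim 4, exchanging its matching edges for its sides would improve the second priority.

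*Every $xy\in M$ has $c_M(xy)\le2$.* A side determines its square. If $x$ has two thin edges other than $xy$, these are the only possible sides at $x$. The same holds for $y$. Otherwise there are at most two thin sides in total.

*An edge $xy\in M$ has at most two uncovered neighbors, and if it has two then $c_M(xy)=0$.* Suppose it has at least two. By maximality they all see only one end, say $x$. Together with $y$, they lie in distinct classes of $x$. So there are exactly two, say $z$ and $z'$. In a square $xyy'x'$, the vertex $x'$ shares a class with one of them, say $z$. Replacing $xy,x'y'$ by $zx',yy',xz'$ would enlarge $M$.

*Every uncovered $z\in A\setminus A_0$ is adjacent to an edge $e\in M$ with $c_M(e)\le1$.* Choose a neighbor $x$ of $z$, with $xz$ thick if possible, and let $xy\in M$. Assume that $c_M(xy)=2$. The matching $M'=M-xy+xz$ also satisfies the first two priorities. By the third, there are two $M'$-squares $xzy_ix_i$, $i=1,2$, with $x_iy_i\in M$.

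Suppose $xx_1$ and $xx_2$ are both thin. Then $y$ lies in the same class of $x$ as $z$, and the $M$-squares at $xy$ use $x_1$ and $x_2$. So $x$ and $y_1$ are nonadjacent common neighbors of the edge $yz$, contrary to Claim 3.

So some $xx_i$ is thick, and hence $zy_i$ is thin. All $M$-squares at $x_iy_i$ must use the one class of $y_i$ that contains neither $x_i$ nor $z$. If there were two such squares, their sides at $y_i$ would be thick, so their sides at $x_i$ would be thin. Together with the classes containing $x$ and $y_i$, this would give $x_i$ four classes. Thus $c_M(x_iy_i)\le1$.

Assign each such $z$ to such an edge. Each $e\in M$ receives at most $2-c_M(e)$ vertices. Its term in (3) therefore pays $1/2$ for each of its ends and for each vertex assigned to it. ∎

For each vertex $u$, put $k(u)=\max\{4,d(u)-6\}$. Let $\sigma=\sum_u(k(u)-4)/2$. Since $A_0$ is independent, $u$ has at most $k(u)$ neighbors in $A_0$.

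**Claim 6.** *Contracting suitable vertices of $A_0$ into neighbors increases $\psi$ by at least $|A_0|/2-\sigma$.*

*Proof.* For each $v\in A_0$, select three edges $vu$ with $d_{L(v)}(u)=2$. The selected edges form a bipartite graph $S$, and the weights $1/k(u)$ form a fractional matching in $S$. The bipartite matching polytope is integral, so $S$ has a matching $M_0$ with
$$\sum_{vu\in M_0}\frac3{k(u)}\ge\sum_{vu\in E(S)}\frac3{k(u)^2}.$$

Contracting $v$ into its partner $u$ deletes nine edges and adds six edges at $u$. On its own, this increases $\psi$ by 2. Two edges $vu,v'u'\in M_0$ *conflict* if they add the same edge. That edge must be $uu'$, so $v'$ is adjacent to $u$. Hence $vu$ has at most $k(u)-1$ conflicts.

Process $M_0$ in a uniformly random order. Contract an edge if the number $j$ of earlier edges conflicting with it is at most 1; this gains at least $2-j$. For each edge, $j$ is uniform on its possible values. So the expected gain from $vu$ is at least $3/k(u)$.

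For some order, therefore, the total gain plus $\sigma$ is at least
$$\sum_{vu\in E(S)}\left(\frac3{k(u)^2}+\frac{k(u)-4}{2k(u)}\right)\ge\frac{|E(S)|}6=\frac{|A_0|}2.$$
Here each term is $3/16$ for $k=4$, is $11/50$ for $k=5$, and is at least $1/6$ for $k\ge6$. ∎

We can now finish. Outside $A$ there are at most twelve vertices of degree 9 and at most one of degree 8. Thus
$$\psi(G)=\tfrac12\sum_v(d(v)-10)\ge\sigma-|A|/2-7.$$

The operations of Claim 6 do not change the neighborhood of any vertex in $A\setminus A_0$. So the gains in Claims 5 and 6 add. The contracted edges form a matching, so the resulting minor has at least $n/2>6$ vertices. It has $\psi\ge-7$, contradicting Mader's bound $\psi\le-15$. This proves Theorem 2. ∎
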